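\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\Om}{\overline\Omega}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ou}{\overline u}
\newcommand{\uu}{\underline u}
\newcommand{\e}{\mathbf e}

\title{The Dirichlet problem for fully nonlinear SPDE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
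We prove that the Dirichlet problem for $du=F(D^2u,Du,x,t)\,dt+H(Du)\circ dB$ is almost surely well posed in every bounded $C^1$ domain and for all continuous data, when $H$ is convex, coercive and at most quadratic. The operator $F$ may be arbitrarily degenerate, and no curvature or barrier condition is imposed on the boundary. Solutions may lose their boundary values and may be discontinuous. They are nevertheless unique almost everywhere, and all Wong--Zakai approximations converge to them. Without noise this is false. Several Brownian motions and nonconvex Hamiltonians are allowed for geometric equations, and for nonnegative solutions with zero boundary values. As an application, we construct stochastic mean curvature flow with a prescribed boundary in an arbitrary $C^1$ container.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the Dirichlet problem
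\begin{equation}\label{E:main}
\begin{cases}
du=F(D^2u,Du,x,t)\,dt+\sum_{i=1}^mH^i(Du)\cdot d\zeta^i&\text{in }\Omega\times(0,T),\\
u=g&\text{on }(\del\Omega\times(0,T))\cup(\Om\times\{0\}).
\end{cases}
\end{equation}
Here $\Omega\subset\RR^d$ is bounded, $F$ is degenerate elliptic, $g$ is continuous, and $\zeta$ is a continuous path in $\RR^m$. We are mainly interested in the case where $\zeta$ is a Brownian motion $B$, so that the equation is meant in the Stratonovich sense.

In the whole space, such equations are handled by the pathwise viscosity solutions of Lions and Souganidis \cite{LS1,LS2,Snotes}. Gassiat and Seeger \cite{GS} brought boundary conditions into this theory by solving the homogeneous Neumann problem in convex domains. They point out that Dirichlet conditions are much harder, even for smooth paths \cite[Section 8.1]{GS}. To our knowledge, \eqref{E:main} has not been treated with nonlinear $H$. For uniformly parabolic equations whose noise is linear in $Du$, boundary regularity was studied by Krylov \cite{Kr}, Gerencs\'er \cite{Ge} and Du \cite{Du}. Porous media equations with nonlinear conservative noise and zero boundary values were solved by kinetic methods in \cite{Cl}.

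When $\zeta$ is smooth, a degenerate equation need not have any solution that takes the values $g$, and the boundary condition is understood in the relaxed viscosity sense \cite{Is89,BP}. Uniqueness then requires conditions that tie the equation to the boundary; see \cite{BP,BB,BR,BDL}. Noise appears to make matters worse, since it reverses the characteristics infinitely often. Each boundary point alternates between inflow and outflow, and a reversal can send a discontinuity into the domain. We show that, for almost every Brownian path, the noise in fact makes all such conditions unnecessary.

\subsection{Well-posedness results: method of proof and main difficulties}
The standing assumptions are given in Section \ref{sec:prelim}. They say that $\Omega$ is $C^1$, that $F$ has the usual structure, that $H$ has order $q\in[1,2]$ in the gradient, and that $H^1$ is coercive of that order. We assume in addition one of the following:
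\begin{enumerate}[(a)]
\item $m=1$ and $H$ is convex;
\item the equation is geometric;
\item $q<2$, $H(0)=0$, $F(0,0,\cdot,\cdot)=0$, $g=0$ on $\del\Omega\times[0,T]$, and $g(\cdot,0)\ge0$.
\end{enumerate}
For almost every Brownian path, and for all such $g$ at once, we prove the following (Theorems \ref{T:main} and \ref{T:wellposed}).
\begin{itemize}
\item Comparison: every subsolution lies below every supersolution almost everywhere.
\item Existence and uniqueness: \eqref{E:main} has exactly one solution, up to null sets.
\item Continuity in the noise: if $\zeta^n\to B$ uniformly, then any solutions driven by $\zeta^n$ converge to it, almost everywhere and in every $L^p$ with $p<\infty$.
\item Boundary values: in case (a), they are attained continuously at almost every time.
\end{itemize}
The first three statements can fail for $\zeta\equiv0$ (Section \ref{sec:example}). Thus, unlike the results of \cite{GS}, they cannot hold for every path.

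The proof has three parts. The first locates the times at which the boundary values are lost. In case (a), a subsolution can exceed $g$ on the boundary at time $t$ only if $\zeta_s-\zeta_t\le o(\sqrt{t-s})$ as $s\uparrow t$. A supersolution can fall below $g$ only under the opposite inequality. By a theorem of Dvoretzky \cite{Dv}, a Brownian path never satisfies both at the same time.

The second part is a doubling of variables. Following Soner \cite{So}, we shift one variable by a small amount $\eta$ to keep it off the boundary. The first part tells us which variable to shift at which time. The shift must follow the normal, so it depends on $x$ and does not commute with the noise. We transport it along the characteristics, which leaves an error of size $o(1)(1+|Du|^q)$ when $q<2$. As the solutions are discontinuous, the gradient may be larger than $1/\eta$, and the error is not small. It is absorbed, however, if the supersolution is driven by $\zeta^1+\eps t$ in place of $\zeta^1$.

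The third part removes this drift. Adding it changes the law of $B$ by $O(\eps)$ in total variation. The largest subsolution and the smallest supersolution therefore have the same law, and since they are ordered, they coincide. The case $q=2$ is critical: the error is then no longer $o(1)(1+|Du|^q)$. We shift only near the exceptional times, and there we add a large adapted drift whose Girsanov cost is small.

Test functions given by Hopf formulas, including the choice that handles a singularity of $F$ at $p=0$, come from \cite{LS2,GS}. That a strictly ordered family of solutions has few gaps is the familiar reason why most level sets do not fatten \cite{BSS}. Selection of a curvature flow by noise was observed in \cite{DLN,SY}. Proving uniqueness by adding a drift and paying for it with Girsanov's theorem is the idea of generalized couplings; see \cite{KS}.

\subsection{Mean curvature flow with a prescribed boundary}
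Case (a) includes motion with normal velocity $-(\text{mean curvature})+dB$, both for level sets and for graphs. Without noise, the level-set Dirichlet problem was solved in mean convex domains in \cite{SZ}; an approach through obstacles is in \cite{BGM}. With noise, the flow has been studied with right-angle contact in \cite{GS} and for periodic graphs in \cite{DHR}. We obtain a unique flow with prescribed boundary in any bounded $C^1$ domain.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the assumptions and the definition of solutions. Section \ref{sec:bdry} studies the boundary values, and Section \ref{sec:test} constructs the test function. The main theorems are proved in Section \ref{sec:wp}. Section \ref{sec:mcf} gives the application and the counterexample, and Section \ref{sec:open} lists open questions. Consistency and stability are proved in the Appendix.

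\subsection{Notation}
We write $\jp p=(1+|p|^2)^{1/2}$ and $Q=\Om\times[0,T)$. The outer normal is $n$, the first basis vector of $\RR^m$ is $\e$, and $\mathbb S^d$ is the space of symmetric matrices. Paths belong to $C([0,T];\RR^m)$ and start at $0$. For a convex function, $^*$ denotes the conjugate; otherwise $^*$ and $_*$ denote the semicontinuous envelopes. The upper and lower half-relaxed limits of a sequence $u^n$ are $u^\star$ and $u_\star$.

\section{Preliminaries}\label{sec:prelim}

The assumptions of this section are in force throughout.

\subsection{The domain}
The set $\Omega$ is bounded and open with $C^1$ boundary, and $g\in C(\Om\times[0,T])$. We fix $N\in C_c^\infty(\RR^d;\RR^d)$ with $N\cdot n\ge1$ on $\del\Omega$. It can be chosen to vanish near any given point of $\Omega$. There is $c>0$ such that, for small $\eta>0$,
\begin{equation}\label{cone}
x\in\del\Omega\ \text{ and }\ |y-x-\eta N(x)|\le c\eta\quad\Longrightarrow\quad y\notin\Om .
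\end{equation}

\subsection{The Hamiltonian}
We assume that $H:\RR^d\to\RR^m$ is continuous, is $C^3$ away from $0$, and satisfies, for some $q\in[1,2]$,
\begin{equation}\label{A:H}
|DH(p)|\le C\jp p^{q-1},\qquad |D^kH(p)|\le C|p|^{q-k}\quad(k=2,3).
\end{equation}
If $q=1$, we also assume that $H$ is either $C^3$ on $\RR^d$ or positively $1$-homogeneous. The first component is coercive: for some $c_0,C_0>0$,
\begin{equation}\label{A:coercive}
H^1(p)+C_0\ge c_0\jp p^q .
\end{equation}
Examples with $m=1$ are $|p|^q$ and $\jp p^q$. Set
\[
\omega(p)=|p|+|p|^{3/2}+|p|^q,\qquad r=\max\{q,3/2\}.
\]
For $p\ne0$ we have $D^2\omega\ge c(|p|^{-1/2}+|p|^{r-2})\Id$, and
\begin{equation}\label{omega}
|D\omega|\le C\jp p^{r-1},\qquad p\cdot D\omega-\omega\ge\tfrac12|p|^r .
\end{equation}

\begin{lemma}\label{L:convex}
Let $f$ be continuous on a ball centered at $0$ and $C^2$ away from $0$. Assume that $|Df-b|\le\lambda$ near $0$ for some vector $b$, and that one of the following holds:
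\begin{enumerate}[(i)]
\item $q>1$ and $|D^2f|\le\lambda|p|^{q-2}$;
\item $|D^2f|\le\lambda\jp p^{-1}$;
\item $f$ is positively $1$-homogeneous and $|D^2f|\le\lambda|p|^{-1}$.
\end{enumerate}
Then $C\lambda\omega\pm f$ are convex, with $C$ depending only on $q$.
\end{lemma}

\begin{proof}
Away from $0$, the matrices $\pm D^2f$ are dominated by $C\lambda$ times the Hessian of $|p|^q$, $|p|^{3/2}$ and $|p|$, respectively. In the last case we use that $D^2f(p)p=0$. On a line through $0$, the derivative of $f$ jumps by at most $2\lambda$, while that of $|p|$ jumps by $2$.
\end{proof}

The lemma applies to each $H^i$, and $|H-H(0)|\le C\omega$. We can therefore fix $c_1>0$ such that
\begin{equation}\label{c1}
\tfrac12\omega+\theta\cdot H\ \text{ is convex and minimal at }0\qquad\text{whenever }|\theta|\le c_1 .
\end{equation}

\subsection{The nonlinearity $F$}
The function $F(X,p,x,t)$ is continuous on $\mathbb S^d\times(\RR^d\setminus\{0\})\times\Om\times[0,T]$ and nondecreasing in $X$. Its envelopes $F^*$ and $F_*$ agree at $X=0$, $p=0$, and their common value is written $F(0,0,x,t)$. We assume that
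\begin{equation}\label{A:growth}
|F(X,p,x,t)|\le C(\|X\|+\jp p^q),
\end{equation}
and that there is a modulus $\varpi$ with the following property. If $p\ne0$, $\varrho:=|x-y|+|p-p'|/|p|\le\frac12$, $\mu,\nu\ge0$, and
\begin{equation}\label{matrix}
Xz\cdot z-Yz'\cdot z'\le\mu|z-z'|^2+\nu|z'|^2\qquad\text{for all }z,z'\in\RR^d,
\end{equation}
then
\begin{equation}\label{A:F}
F(X,p,x,t)-F(Y,p',y,t)\le C(\mu\varrho^2+\nu)+\varpi(\varrho)\jp p^q .
\end{equation}
This holds for $F=\tr[\Sigma\Sigma^{\sf T}X]+b(x,t)\cdot p+f(x,t)$ if $b$ and $f$ are continuous and $\Sigma(p,x,t)$ is bounded with $|\Sigma(p,x,t)-\Sigma(p',y,t)|\le C\varrho$. It is preserved under suprema and infima of families with uniform constants. The case $F=0$ is allowed.

The equation is called \emph{geometric} if $q=1$, $H$ is positively $1$-homogeneous, and $F(\lambda X+\lambda'p\otimes p,\lambda p,x,t)=\lambda F(X,p,x,t)$ for $\lambda>0$ and $\lambda'\in\RR$.

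\subsection{Definition of solutions}
Consider first $du=|u_x|\,d\zeta$ on the half-line, with $u(x,0)=x$ and $u(0,t)=0$. If $\zeta$ rises by $a$, the viscosity solution becomes $x+a$, and the boundary value is lost. If $\zeta$ then falls by $b<a$, the solution equals $0$ for $x<b$ and $x+a-b$ for $x>b$. So we must allow both relaxed boundary conditions and interior jumps.

For $\zeta\in C^1$, we call $u$ a \emph{classical subsolution} if it is an upper semicontinuous viscosity subsolution in the relaxed sense of \cite[Section 7]{CIL} and $u(\cdot,0)\le g(\cdot,0)$. This means that the subsolution inequality holds at all points of $\Om\times(0,T)$, except possibly at boundary points where $u\le g$.

For a continuous path we use generalized sup-convolutions, as in \cite[Section 2]{GS}. Given $\delta>0$ and $\xi\in C^1([0,T];\RR^m)$, set
\[
\Theta_t=\delta\omega+(\xi_t-\zeta_t)\cdot H,\qquad K_t=\Theta_t^* .
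\]
The pair $(\delta,\xi)$ is \emph{admissible} at $t$ if $\Theta_t-\delta'\omega$ is convex for some $\delta'>0$. By \eqref{c1}, this is an open condition in $(t,\zeta)$. At admissible times $K_t$ is finite, superlinear and $C^1$.

\begin{definition}\label{D:sol}
An upper semicontinuous $u:Q\to[-\infty,\infty)$ is a \emph{subsolution} for $\zeta$ if $u(\cdot,0)\le g(\cdot,0)$ and the following holds. Let $(\delta,\xi)$ be admissible at $t_0\in(0,T)$, and let
\begin{equation}\label{U}
U(y,t)=\max_{x\in\Om}\{u(x,t)-K_t(x-y)\},\qquad y\in\RR^d .
\end{equation}
If $\phi$ is $C^2$ in $y$ and $C^1$ in $t$, and $U-\phi$ has a finite local maximum at $(y_0,t_0)$, then there is a maximizer $x_0$ in \eqref{U} such that either
\begin{equation}\label{alt}
x_0\in\del\Omega\quad\text{and}\quad u(x_0,t_0)\le g(x_0,t_0),
\end{equation}
or
\begin{equation}\label{ineq}
\phi_t\le F^*(D^2\phi,D\phi,x_0,t_0)+H(D\phi)\cdot\dot\xi\qquad\text{at }(y_0,t_0).
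\end{equation}
For a geometric equation we require the same of $\theta\circ u$, with datum $\theta\circ g$, for every bounded, continuous, nondecreasing $\theta$.

A function $v$ is a \emph{supersolution} if $-v$ is a subsolution for the path $-\zeta$, the datum $-g$, and the nonlinearities $-F(-X,-p,x,t)$ and $H(-p)$. A \emph{solution} is a class of almost everywhere equal functions that contains both a subsolution and a supersolution.
\end{definition}

Let $\ou[\zeta]$ be the pointwise supremum of all subsolutions for $\zeta$, and $\uu[\zeta]$ the pointwise infimum of all supersolutions. The next result is proved in the Appendix.

\begin{proposition}\label{P:basic}
\begin{enumerate}[(i)]
\item If $\zeta\in C^1$, classical subsolutions are subsolutions.
\item If $\zeta^n\to\zeta$ uniformly and $u^n$ is a subsolution for $\zeta^n$, then $u^\star$ is a subsolution for $\zeta$.
\item The map $(\zeta,x,t)\mapsto\ou[\zeta](x,t)$ is upper semicontinuous, and $(\zeta,x,t)\mapsto\uu[\zeta](x,t)$ is lower semicontinuous.
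\item For every $\zeta$ there are a bounded subsolution $u$ and a bounded supersolution $v$ with $v\le u$. In particular, $\uu[\zeta]\le\ou[\zeta]$.
\end{enumerate}
\end{proposition}

\section{Behavior at the boundary}\label{sec:bdry}

In this section $u$ is a subsolution for $\zeta$. Each statement has a counterpart for supersolutions, in which $\zeta$ is replaced by $-\zeta$.

\subsection{Barriers}

\begin{lemma}\label{L:sup}
Let $M$ be the maximum of $g$ on the parabolic boundary. Then
\[
u\le M+2|H(0)|\,\|\zeta\|_\infty+T\sup F(0,0,\cdot,\cdot)_+ .
\]
\end{lemma}

\begin{proof}
Take $\xi=0$ and $\delta>\|\zeta\|_\infty/c_1$. Then $\min K_t=\zeta_t\cdot H(0)$. Let $A>\sup F(0,0,\cdot,\cdot)_+$, $t_1<T$ and $\eps>0$. At a maximum point of $U-At-\eps/(t_1-t)$ in $\RR^d\times[0,t_1)$, inequality \eqref{ineq} cannot hold. So either $t=0$ or \eqref{alt} holds, and the maximum is at most $M+|H(0)|\|\zeta\|_\infty$. Since $\max_yU(y,t)=\max_xu(x,t)-\zeta_t\cdot H(0)$, the result follows.
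\end{proof}

\begin{lemma}\label{L:barrier}
Let $0\le s<t_1<T$, $x_1\in\RR^d$, $b\in\RR$, $k\ge1$ and $\delta\ge0$. Assume that $\delta\omega+(\zeta_s-\zeta_t)\cdot H$ is convex for $t\in[s,t_1]$, and set
\[
\Psi(x,t)=b+\sup_p\Big\{p\cdot(x-x_1)-\frac{|p|^2}{4k}-\delta\omega(p)-(\zeta_s-\zeta_t)\cdot H(p)\Big\}.
\]
If $u(\cdot,s)\le\Psi(\cdot,s)$ on $\Om$ and $g\le\Psi$ on $\del\Omega\times[s,t_1]$, then
\[
u\le\Psi+Ck(t-s)\qquad\text{on }\Om\times[s,t_1).
\]
The constant depends only on $F$, $H$, $T$, and bounds for $|b|$, $\|g\|_\infty$ and $\|\zeta\|_\infty$.
\end{lemma}

\begin{proof}
A small increase of $\delta$ changes $\Psi$ by a uniformly small amount, which we can compensate by increasing $b$. So we may assume that $\delta$ and the constant path $\xi\equiv\zeta_s$ are admissible on $[s,t_1]$. With $\psi(y)=b+k|y-x_1|^2$, convex duality gives
\[
\Psi(x,t)=\min_y\{\psi(y)+K_t(x-y)\}.
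\]
Suppose that $U-\psi-A(t-s)-\eps/(t_1-t)$ has a positive maximum over $\RR^d\times[s,t_1)$, at $(y,t)$. Then $u(x,t)>\Psi(x,t)$ for every maximizer $x$ in \eqref{U}. Hence $t>s$ and \eqref{alt} fails. Moreover $|D\psi(y)|^2=4k(\psi(y)-b)\le Ck$, because $\psi(y)<U(y,t)\le C$. Now \eqref{ineq} and \eqref{A:growth} give $A\le Ck$. For larger $A$ we therefore have $U\le\psi+A(t-s)$, which is the claim.
\end{proof}

\begin{lemma}\label{L:initial}
For every compact set $\mathcal K$ of paths and every $\vartheta>0$, there is $t_*>0$ such that $u\le g+\vartheta$ on $\Om\times[0,t_*]$ whenever $\zeta\in\mathcal K$.
\end{lemma}

\begin{proof}
Fix $x_1\in\Om$ and let $b=g(x_1,0)+\vartheta/2$. Choose $k$, independent of $x_1$, such that $g(x,t)\le b-\vartheta/4+k|x-x_1|^2$ for all small $t$. Apply Lemma \ref{L:barrier} with $s=0$ and $\delta=\max_{[0,t_1]}|\zeta|/c_1$. As $t_1\to0$, the barrier $\Psi$ tends to $b+k|x-x_1|^2$, uniformly in $x$, $x_1$ and $\zeta\in\mathcal K$. It remains to evaluate the conclusion at $x=x_1$.
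\end{proof}

\subsection{Attainment of the boundary values}
For the rest of this section, $m=1$ and $H$ is convex.

\begin{lemma}\label{L:run}
For every compact set $\mathcal K$ of paths and every $\vartheta\in(0,1)$, there is $a_0\in(0,1)$ with the following property. Let $\zeta\in\mathcal K$, $x_0\in\del\Omega$ and $0\le s<t_0<T$, and assume that
\[
\zeta_s=\max_{[s,t_0]}\zeta,\qquad L:=\zeta_s-\zeta_{t_0}>0,\qquad \max\{t_0-s,\ |x_1-x_0|,\ 1/k\}\le a_0 .
\]
Set $b=g(x_0,t_0)+\vartheta$. If $u(x,s)\le b+k|x-x_1|^2$ on $\Om$, then
\begin{equation}\label{run}
u(x,t_0)\le b+\sup_p\Big\{p\cdot(x-x_1)-\frac{|p|^2}{4k}-LH(p)\Big\}+Ck(t_0-s).
\end{equation}
\end{lemma}

\begin{proof}
Choose $t_1\in(t_0,t_0+a_0)$ with $\zeta\le\zeta_s$ on $[s,t_1]$. We apply Lemma \ref{L:barrier} with $\delta=0$, and only the lateral condition needs checking. There is $P$, independent of small $a_0$, such that $g(x,t)\le b-\vartheta/2+P|x-x_0|$ for $|t-t_0|\le a_0$. Taking $p$ of length $P$ in the direction of $x-x_1$ gives
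\[
\Psi(x,t)\ge b+P|x-x_0|-Pa_0-P^2a_0-(\zeta_s-\zeta_t)\max_{|p|\le P}|H(p)| .
\]
This is at least $g(x,t)$ if $a_0$ is small.
\end{proof}

Because $\del\Omega$ is $C^1$, the point $x_1=x_0+a\,n(x_0)$ satisfies $\dist(x_1,\Omega)=(1-o(1))a$ as $a\to0$, uniformly in $x_0$.

\begin{proposition}\label{P:attain}
If $t_0\in(0,T)$ and $\displaystyle\limsup_{s\uparrow t_0}\frac{\zeta_s-\zeta_{t_0}}{\sqrt{t_0-s}}>0$, then $u\le g$ on $\del\Omega\times\{t_0\}$.
\end{proposition}

\begin{proof}
Suppose that $M=u(x_0,t_0)-g(x_0,t_0)>0$ at some $x_0\in\del\Omega$. There are $c>0$ and a sequence $\tau\to0$ with $\zeta_{t_0-\tau}-\zeta_{t_0}\ge c\sqrt\tau$. Let $s$ maximize $\zeta$ on $[t_0-\tau,t_0]$, so that $L\ge c\sqrt\tau$. For a constant $\lambda>cc_0$, put
\[
a=\lambda\sqrt\tau,\qquad x_1=x_0+a\,n(x_0),\qquad k=M/a^2 .
\]
Fix $\vartheta\in(0,1)$. For small $\tau$ we have $k|x-x_1|^2\ge M-\vartheta/2$ on $\Om$. By upper semicontinuity, $u(x,s)\le g(x_0,t_0)+M+\vartheta/2$ in a fixed neighborhood of $x_0$. Outside this neighborhood, $k|x-x_1|^2\to\infty$. So Lemma \ref{L:run} applies.

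Since $H(p)\ge c_0|p|-C_0$, the supremum in \eqref{run} at $x=x_0$ is at most $k(a-c_0L)_+^2+C_0L$. Letting $\tau\to0$, we find that
\[
M\le\vartheta+M\big[(1-cc_0/\lambda)^2+C/\lambda^2\big].
\]
The bracket is less than $1$ for large $\lambda$. Letting $\vartheta\to0$ gives a contradiction.
\end{proof}

For quadratic Hamiltonians we need a uniform version.

\begin{proposition}\label{P:attain2}
Let $q=2$. For every compact set $\mathcal K$ of paths and every $\vartheta>0$, the following holds for all small $\rho$. If $\zeta\in\mathcal K$, $\rho\le t_0<T$, and $\max_{[t_0-\rho,t_0]}\zeta-\zeta_{t_0}\ge\rho^{3/4}$, then
\[
u(x,t_0)\le g(x,t_0)+\vartheta\qquad\text{whenever }\dist(x,\del\Omega)\le\rho^{2/5}.
\]
\end{proposition}

\begin{proof}
Let $R\ge1+\|g\|_\infty$ be an upper bound for all subsolutions with $\zeta\in\mathcal K$. Let $x_0\in\del\Omega$ be nearest to $x$, and let $s$ maximize $\zeta$ on $[t_0-\rho,t_0]$. Apply Lemma \ref{L:run} with $\min\{\vartheta,1\}/2$ in place of $\vartheta$, and with $a=\rho^{2/5}$, $x_1=x_0+a\,n(x_0)$ and $k=8R/a^2$. Its last hypothesis holds because $k|\cdot-x_1|^2\ge2R$ on $\Om$. By \eqref{A:coercive}, the last two terms of \eqref{run} sum to at most
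\[
\frac{a^2}{c_0L}+C_0L+Ck\rho\le C\rho^{1/20}+C_0L+C\rho^{1/5}.
\]
This tends to $0$ with $\rho$, uniformly on $\mathcal K$, and so does $g(x_0,t_0)-g(x,t_0)$.
\end{proof}

\section{The test function}\label{sec:test}

Fix $\kappa\in(0,1/10)$ and $A,R_1\ge1$. Let $\zeta$ have H\"older norm at most $A$ with exponent $1/(2+\kappa)$. In this section, constants may depend on $\kappa$, $A$ and $R_1$. For small $\eta>0$, set
\[
\ell=\eta^{1+\kappa},\qquad\delta=\ell^r,\qquad\bar\sigma=\delta\eta^{\kappa-1},\qquad P=(8R_1)^{1/r}/\ell .
\]
Here $\eta$ is the size of the shift, and $\ell\ll\eta$ is the scale of the penalization. We have
\begin{equation}\label{scales}
\eta\bar\sigma=\eta^\kappa\delta,\qquad\bar\sigma P^{r-1}\le C\eta^{2\kappa},\qquad\delta P^{r-1}\le C\ell .
\end{equation}
Mollifying $\zeta$ at two different scales gives smooth paths $\xi$ and $\tilde\xi$ with
\[
|\xi-\zeta|\le c_1\delta,\quad|\dot\xi|\le C\delta^{-1-\kappa},\qquad
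|\tilde\xi-\zeta|\le\bar\sigma/2,\quad|\dot{\tilde\xi}|\le C\bar\sigma^{-1-\kappa}.
\]
The path $\sigma=\xi-\tilde\xi$ satisfies $|\sigma|\le\bar\sigma$. Since $r(1+\kappa)^2\le r+5\kappa$ and $(r-1+3\kappa)(1+\kappa)\le r-1+5\kappa$,
\begin{equation}\label{rates}
\eta|\dot{\tilde\xi}|+\eta^2|\dot\xi|+\eta^2/\delta+\eta\le C\eta^{2-r-5\kappa}.
\end{equation}

Let $\chi:\RR^d\times[0,T]\to\RR$ be smooth, with
\begin{equation}\label{chi}
\|\chi(\cdot,t)\|_{C^2}\le A,\qquad|\chi_t|\le A\eta^{-1/2}.
\end{equation}
Put $\iota(t)=0$ if $\chi(\cdot,t)\equiv0$, and $\iota(t)=1$ otherwise. The shift is $\eta V$, where $V=\chi N$. For $|p|\le P$ define
\[
\mathcal G(y,p,t)=p\cdot V\Big(y+\sum_i\sigma^i_tDH^i(p),t\Big),\qquad\mathcal G(y,0,t)=0,\qquad\Gamma=\delta\omega+\eta\mathcal G .
\]
Thus $\mathcal G$ is the function $p\cdot V(y,t)$ transported along the characteristics of $H\cdot d\sigma$. The test function is
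\[
\Phi(x,y,t)=\max_{|p|\le P}\{p\cdot(x-y)-\Gamma(y,p,t)\}\ge0 .
\]

\begin{lemma}\label{L:test}
For small $\eta$, the maximizer $p$ is unique. At any point where $\Phi\le R_1$, the following hold.
\begin{enumerate}[(i)]
\item $|p|<P$ and $|x-y-\eta V(y,t)|\le C\delta\jp p^{r-1}\le C\ell$.
\item If $p=0$, then $\Phi(x',y',t')\le C_\eta|(x',y',t')-(x,y,t)|^3$ nearby.
\item If $p\ne0$, then $\Phi$ is $C^2$ nearby and $D_x\Phi=p$. The vector $p'=-D_y\Phi$ satisfies $|p-p'|\le C\iota\eta|p|$. Moreover,
\[
D^2_{(x,y)}\Phi\,(z,z')\cdot(z,z')\le\mu|z-z'|^2+\nu|z'|^2,
\]
where $\mu=C\delta^{-1}\jp p^{2-r}$ and $\nu=C\iota(\mu\eta^2+\eta|p|)$, and
\begin{equation}\label{residual}
\big|\Phi_t-(H(p)-H(p'))\cdot\dot\xi\big|\le C\big(\iota\,\eta^{2-r-5\kappa}+\eta^{1/2}\big)\jp p^q .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{A:H} and \eqref{scales}, $\bar\sigma(|DH|+|p||D^2H|)\le C\eta^{2\kappa}$ for $0<|p|\le P$. Differentiating $\mathcal G$ therefore gives
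\begin{equation}\label{G}
\begin{gathered}
|\mathcal G_p-V(y,t)|\le C\bar\sigma\jp p^{q-1},\qquad|\mathcal G_{pp}|\le C\bar\sigma(|D^2H|+|p||D^3H|),\\
|\mathcal G_y|+|\mathcal G_{yy}|\le C\iota|p|,\qquad|\mathcal G_{py}|\le C\iota .
\end{gathered}
\end{equation}
If $H$ is $1$-homogeneous, so is $\mathcal G$ as a function of $p$. Hence Lemma \ref{L:convex} applies to $\mathcal G$ in every case, with $\lambda=C\bar\sigma$. As $\eta\bar\sigma=\eta^\kappa\delta$, we conclude that
\begin{equation}\label{Gconvex}
\Gamma-\tfrac\delta2\omega\quad\text{is convex in }p .
\end{equation}
In particular the maximizer is unique. Write $f(\hat p)=\hat p\cdot(x-y)-\Gamma(y,\hat p,t)$.

(i) The function $s\mapsto f(sp)+\frac\delta2\omega(sp)$ is concave on $[0,1]$ and vanishes at $0$. Its value at $1$ is thus at least its left derivative there. Since $f(sp)$ is maximal at $s=1$, \eqref{omega} gives
\[
\Phi\ge\tfrac\delta2(p\cdot D\omega-\omega)\ge\tfrac\delta4|p|^r .
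\]
So $|p|<P$, and $x-y$ lies in the subdifferential of $\Gamma(y,\cdot,t)$ at $p$. The estimate follows from \eqref{omega}, \eqref{scales} and \eqref{G}.

(ii) By \eqref{Gconvex}, $f+\frac\delta2|\cdot|^{3/2}$ is concave. It has the same directional derivatives at $0$ as $f$, so it is nonpositive. Moving $(x,y,t)$ by a distance $s$ changes $f(\hat p)$ by at most $C_\eta s|\hat p|$. The new value of $\Phi$ is therefore at most $\sup_{\hat p}\{C_\eta s|\hat p|-\frac\delta2|\hat p|^{3/2}\}$, which is a multiple of $s^3$.

(iii) The implicit function theorem applies to $\Gamma_p=x-y$, because $\Gamma_{pp}\ge c\delta|p|^{r-2}\Id$. It gives
\[
D_x\Phi=p,\qquad p'=p+\eta\mathcal G_y,\qquad\Phi_t=-\eta\mathcal G_t,
\]
and, with $w=z-z'-\eta\mathcal G_{py}z'$,
\[
D^2\Phi\,(z,z')\cdot(z,z')=\Gamma_{pp}^{-1}w\cdot w-\eta\mathcal G_{yy}z'\cdot z' .
\]
The bounds on $p-p'$ and on the Hessian now follow from \eqref{G}.

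Finally, let $J^i=\eta\mathcal G_y\cdot DH^i(p)$, so that $|J|\le C\iota\eta\jp p^q$. The definition of $\mathcal G$ and Taylor's formula give
\[
\Phi_t=-J\cdot\dot\sigma-\eta\,p\cdot V_t,\qquad H(p)-H(p')=-J+O(\iota\eta^2\jp p^q).
\]
As $\dot\xi-\dot\sigma=\dot{\tilde\xi}$, we obtain
\[
\Phi_t-(H(p)-H(p'))\cdot\dot\xi=J\cdot\dot{\tilde\xi}-\eta\,p\cdot V_t+O(\iota\eta^2|\dot\xi|\jp p^q).
\]
Then \eqref{residual} follows from \eqref{rates} and \eqref{chi}.
\end{proof}

\section{Well-posedness}\label{sec:wp}

\subsection{A general estimate}
The following comparison result is deterministic, and it uses none of (a), (b), (c). Hypothesis (S) says that the shift has the correct sign wherever the boundary condition could interfere. Hypothesis (M) provides the margin that absorbs the errors.

\begin{proposition}\label{P:key}
Let $\kappa\in(0,1/10)$, $A,R\ge1$, $\vartheta,\eps>0$, $0\le t_0<T_1<T$, and $x_0\in\Omega\setminus\operatorname{supp}N$. There is $\eta_0>0$, depending only on these quantities and on $\Omega,N,F,H,g$, such that the following holds for $\eta\le\eta_0$.

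Let $\zeta$ and $\chi$ be as in Section \ref{sec:test}, and let $h\in C^1([0,T])$ with $h_0=0$. Let $u\le R$ be a subsolution for $\zeta$, and let $v\ge-R$ be a supersolution for $\zeta+h\e$. Assume:
\begin{itemize}
\item[(M)] $\dot h\ge\max\{\eps,\ \iota\,\eta^{2-r-6\kappa}\}$ on $[0,T_1]$.
\item[(S)] If $t\le T_1$, $x,y\in\Om$, $|x-y|\le\sqrt\eta$ and $u(x,t)-v(y,t)>\vartheta$, then
\begin{align*}
x\in\del\Omega\text{ and }u(x,t)\le g(x,t)&\quad\Longrightarrow\quad\chi(y,t)=-1,\\
y\in\del\Omega\text{ and }v(y,t)\ge g(y,t)&\quad\Longrightarrow\quad\chi(y,t)=1 .
\end{align*}
\end{itemize}
Then
\begin{equation}\label{key}
u(x_0,t_0)\le v(x_0,t_0)+\vartheta+\eps+C_0h_{t_0}+\frac\eps{T_1-t_0}.
\end{equation}
\end{proposition}

\begin{proof}
Use the objects of Section \ref{sec:test} with $R_1=2R+1$. Let $U$ be the convolution \eqref{U} of $u$ for the pair $(\delta,\xi)$. Let $W$ be the corresponding convolution of $v$ for $(\delta,\xi+h\e)$, namely
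\[
W(\hat y,t)=\min_{y\in\Om}\{v(y,t)+\check K_t(\hat y-y)\},\qquad\check K_t=(\delta\omega+(\zeta_t-\xi_t)\cdot H)^* .
\]
By \eqref{c1}, both pairs are admissible. By \eqref{c1}, \eqref{A:H} and \eqref{omega}, each of the two kernels $K$ satisfies
\begin{equation}\label{kernel}
|K_t(0)|\le C\delta,\qquad K_t\ge K_t(0),\qquad DK_t(z)=p\ \Longrightarrow\ |z|\le C\delta\jp p^{r-1}.
\end{equation}
Also $\Phi(x_0,x_0,t)=0$ for small $\eta$, since $V$ vanishes near $x_0$ and $\bar\sigma|DH|\le C\eta^{2\kappa}$.

Suppose that \eqref{key} fails. Then
\[
U(\hat x,t)-W(\hat y,t)-\Phi(\hat x,\hat y,t)-C_0h_t-\frac\eps{T_1-t}
\]
attains a maximum larger than $\vartheta+\eps/2$ over $\RR^{2d}\times[0,T_1)$. Denote a maximum point by $(\hat x,\hat y,t)$. There $\Phi\le R_1$, so Lemma \ref{L:test} applies. Let $p$ and $p'$ be as in that lemma, with $p'=0$ if $p=0$.

\emph{Step 1: the boundary plays no role.}
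Let $x$ and $y$ be any optimizers for $U(\hat x,t)$ and $W(\hat y,t)$. Then $u(x,t)-v(y,t)>\vartheta$. The first-order conditions in $\hat x$ and $\hat y$ give $DK_t(x-\hat x)=p$ and $D\check K_t(\hat y-y)=p'$. By \eqref{kernel} and Lemma \ref{L:test}(i),
\begin{equation}\label{xy}
|x-y-\eta\chi(y,t)N(y)|\le C\delta\jp p^{r-1}\le C\eta^{1+\kappa}.
\end{equation}
In particular $|x-y|\le C\eta\le\sqrt\eta$. It follows that $t>0$, since $u(x,0)-v(y,0)\le g(x,0)-g(y,0)\le\vartheta$.

If $x\in\del\Omega$ and $u(x,t)\le g(x,t)$, then $\chi(y,t)=-1$ by (S), and \eqref{xy} and \eqref{cone} give $y\notin\Om$. If $y\in\del\Omega$ and $v(y,t)\ge g(y,t)$, then $\chi(y,t)=1$ and $x\notin\Om$. Both conclusions are absurd. So the boundary alternatives in Definition \ref{D:sol} fail for all optimizers.

Suppose that points converge to $(\hat x,t)$ and the values of $U$ converge too. Then optimizers converge along a subsequence to an optimizer, together with the values of $u$. Hence \eqref{alt} also fails at all nearby points where $U$ has a nearby value, and \eqref{ineq} extends to limiting jets at $(\hat x,t)$. The same holds for $W$.

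We may therefore apply the parabolic theorem of sums \cite[Theorem 8.3]{CIL}. Its hypothesis on time derivatives follows from \eqref{ineq}, once $U$ is truncated from below and $W$ from above, slightly beyond their values at the maximum point.

\emph{Step 2: the case $p=0$.}
We replace $\Phi$ by the cubic function of Lemma \ref{L:test}(ii), whose first and second derivatives vanish at the point. This gives matrices $X\le0\le Y$ and optimizers $x,y$ such that
\[
(H^1(0)+C_0)\dot h\le F^*(X,0,x,t)-F_*(Y,0,y,t)\le F(0,0,x,t)-F(0,0,y,t).
\]
The left side is at least $c_0\eps$, and the right side tends to $0$ with $\eta$. This is a contradiction.

\emph{Step 3: the case $p\neq0$.}
We obtain numbers $a,b$ with $a-b\ge\Phi_t+C_0\dot h$, matrices $X,Y$, and optimizers $x,y$ such that
\[
a\le F(X,p,x,t)+H(p)\cdot\dot\xi,\qquad b\ge F(Y,p',y,t)+H(p')\cdot\dot\xi+H^1(p')\dot h .
\]
The matrices satisfy \eqref{matrix} with constants as close as we wish to those of Lemma \ref{L:test}(iii). We have $\varrho\le C\eta$ in \eqref{A:F}. If $\iota(t)=1$, then \eqref{rates} gives
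\[
\mu\varrho^2+\nu\le C\eta^2\delta^{-1}\jp p^{2-r}+C\eta|p|\le C\eta^{2-r-5\kappa}\jp p^q .
\]
If $\iota(t)=0$, then $p=p'$ and $\nu=0$, and \eqref{xy} gives
\[
\mu\varrho^2\le C\delta\jp p^r\le C\delta P^{r-q}\jp p^q\le C\ell\jp p^q .
\]
Now subtract the two inequalities and use \eqref{A:F} and \eqref{residual}. The result is
\[
(H^1(p')+C_0)\dot h\le C\big(\iota\,\eta^{2-r-5\kappa}+\eta^{1/2}+\varpi(C\eta)\big)\jp p^q .
\]
By \eqref{A:coercive}, the left side is at least $\frac12c_0\dot h\jp p^q$. This contradicts (M) for small $\eta$.
\end{proof}

\subsection{Almost sure uniqueness}
From now on, $B$ is a standard Brownian motion in $\RR^m$. The quantities below are measurable by Proposition \ref{P:basic}(iii).

\begin{theorem}\label{T:main}
Assume one of {\rm(a)}, {\rm(b)}, {\rm(c)}. Then, for every $(x_0,t_0)\in\Omega\times[0,T)$,
\[
\ou[B](x_0,t_0)=\uu[B](x_0,t_0)\qquad\text{almost surely.}
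\]
\end{theorem}

\begin{proof}
Fix $T_1\in(t_0,T)$, and choose $N$ vanishing near $x_0$. We drop the argument $(x_0,t_0)$ from $\ou$ and $\uu$.

\emph{Step 1: reduction.}
We claim that, for every $\vartheta>0$ and all small $\eps>0$, there are adapted $C^1$ processes $h^n$, each starting at $0$ and with bounded derivative, such that $\EE\int_0^T(\dot h^n-\eps)^2dt\to0$ and, almost surely,
\begin{equation}\label{claim}
\ou[B]\le\liminf_{n\to\infty}\uu[B+h^n\e]+\vartheta+C\eps .
\end{equation}
Here $C$ is deterministic and independent of $\vartheta$ and $\eps$.

Assume the claim. By Girsanov's theorem, $B+h^n\e$ is a Brownian motion under an equivalent measure. The relative entropy of the original measure with respect to this one is $\frac12\EE\int(\dot h^n)^2dt$. Pinsker's inequality thus gives, for bounded measurable $f$,
\[
|\EE f(B+h^n\e)-\EE f(B)|\le\|f\|_\infty\Big(\EE\int_0^T(\dot h^n)^2dt\Big)^{1/2}.
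\]
Take $f=\arctan\uu[\cdot]$. Then \eqref{claim} and Fatou's lemma yield
\[
\EE\arctan\ou[B]\le\EE\arctan\uu[B]+\vartheta+C'\eps .
\]
Let $\vartheta,\eps\to0$. As $\uu[B]\le\ou[B]$, the theorem follows.

It remains to prove the claim. When $q<2$, we take $h^n_t=\eps t$ and fix $\kappa<(2-r)/6$. Then (M) holds for small $\eta$, whatever $\chi$ is. In Steps 2 and 3, $u$ is any subsolution for $B$ and $v$ is any supersolution for $B+\eps t\,\e$.

\emph{Step 2: case {\rm(a)} with $q<2$, and case {\rm(c)}.}
Consider the compact sets
\begin{align*}
Z^+&=\{t\le T_1:\ u(x,t)\ge g(x,t)+\vartheta\text{ for some }x\in\del\Omega\},\\
Z^-&=\{t\le T_1:\ v(x,t)\le g(x,t)-\vartheta\text{ for some }x\in\del\Omega\}.
\end{align*}
We show that they are disjoint. In case (c), Lemma \ref{L:sup} gives $v\ge0$, so $Z^-$ is empty. In case (a), neither set contains $0$. Dvoretzky's theorem \cite{Dv}, after reversing time, states that almost surely
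\[
\limsup_{s\uparrow t}\frac{|B_t-B_s|}{\sqrt{t-s}}>0\qquad\text{for every }t\in(0,T].
\]
If this holds with $B_s-B_t$ in the numerator, then $t\notin Z^+$ by Proposition \ref{P:attain}. Otherwise it holds with $B_t-B_s$, and hence also for the path $B+\eps t$. Then $t\notin Z^-$.

Choose a smooth $\chi=\chi(t)$ that equals $\pm1$ in a neighborhood of $Z^\pm$. Then (S) holds for small $\eta$. Indeed, the premise of its second implication gives $u(x,t)>g(y,t)+\vartheta$ with $y\in\del\Omega$. By upper semicontinuity, such times accumulate only in $Z^+$ as $\eta\to0$. The first implication is checked in the same way. Proposition \ref{P:key} gives \eqref{key}, and taking the supremum over $u$ and the infimum over $v$ gives \eqref{claim}.

\emph{Step 3: case {\rm(b)}.}
Suppose that $u(x_0,t_0)>v(x_0,t_0)$. Choose a continuous nondecreasing $\theta$, with values in $[0,1]$, such that $\theta(u(x_0,t_0))=1$ and $\theta(v(x_0,t_0))=0$. We apply Proposition \ref{P:key} to $\theta\circ u$ and $\theta\circ v$, with datum $\theta\circ g$ and with $2/3$ in place of $\vartheta$.

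The premise of the first implication in (S) forces $\theta(g(x,t))>2/3$. That of the second forces $\theta(g(y,t))<1/3$. So (S) holds for small $\eta$ if we take $\chi=-1$ near $\{\theta\circ g\ge2/3\}$ and $\chi=1$ near $\{\theta\circ g\le1/3\}$. Then \eqref{key} reads $1\le2/3+C\eps$, which is false for small $\eps$. Thus $u(x_0,t_0)\le v(x_0,t_0)$, and \eqref{claim} follows.

\emph{Step 4: case {\rm(a)} with $q=2$.}
Let $\kappa=1/384$, $\eta=2^{-n}$ and $\rho=\eta^{1/4}$. Extend $B$ by $0$ to negative times, and set
\[
D^+_t=\max_{[t-\rho,t]}B-B_t,\qquad D^-_t=B_t-\min_{[t-\rho,t]}B .
\]
Define the adapted process $h^n$ by $h^n_0=0$ and
\[
\dot h^n_t=\eps+\eta^{-6\kappa}\min\Big\{1,\big(4-\rho^{-3/4}\min\{D^+_t,D^-_t\}\big)_+\Big\}.
\]
For $t\ge\rho$, each of $D^\pm_t$ has the law of $|B_\rho|$, and so it is below $4\rho^{3/4}$ with probability at most $C\rho^{1/4}$. Hence
\[
\EE\int_0^T(\dot h^n-\eps)^2dt\le C\eta^{-12\kappa}\rho^{1/4}=C\eta^{1/32}.
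\]
These bounds are summable, so almost surely $B+h^n\to B+\eps t$ uniformly. In particular, $B$ and all the paths $B+h^n$ lie in one compact set $\mathcal K$, and Lemma \ref{L:sup} provides a common bound $R$.

Almost surely, for all large $n$,
\begin{equation}\label{D}
|D^\pm_t-D^\pm_s|\le\rho^{3/4}\ \text{ if }|t-s|\le\rho^2,\qquad D^+_t+D^-_t\ge5\rho^{3/4}\ \text{ if }t\in[\rho,T].
\end{equation}
The first bound follows from the H\"older continuity of $B$. For the second, note that $D^+_t+D^-_t$ is the oscillation of $B$ on $[t-\rho,t]$. This window contains an interval of a fixed grid of mesh $\rho/2$. Splitting that interval into eight equal parts shows that the oscillation on it is below $5\rho^{3/4}$ with probability at most $C\rho^2$. A union bound over the grid and the Borel--Cantelli lemma give \eqref{D}.

Let $\chi^0_t=\mathbf 1_{\{D^+_t\le2\rho^{3/4}\}}-\mathbf 1_{\{D^-_t\le2\rho^{3/4}\}}$. Let $\chi(t)$ be its average over $[t-\rho^2,t]$ against a smooth kernel, so that $|\dot\chi|\le C\rho^{-2}=C\eta^{-1/2}$. By \eqref{D}:
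\begin{itemize}
\item if $\chi(t)\ne0$, then $\min\{D^+_t,D^-_t\}\le3\rho^{3/4}$, and so (M) holds;
\item if $t\ge2\rho$ and $D^\pm_t\le\rho^{3/4}$, then $\chi(t)=\pm1$.
\end{itemize}

We check (S) for any subsolution $u$ for $B$ and any supersolution $v$ for $B+h^n$. For large $n$, the premise of the second implication gives $u(x,t)>g(x,t)+\vartheta/2$ and $\dist(x,\del\Omega)\le\sqrt\eta\le\rho^{2/5}$. Lemma \ref{L:initial} then gives $t\ge2\rho$, and Proposition \ref{P:attain2} gives $D^+_t<\rho^{3/4}$. Hence $\chi(t)=1$.

The first implication is symmetric. There we use that $h^n$ is increasing, so that the rise of $B+h^n$ above its minimum on $[t-\rho,t]$ is at least $D^-_t$.

All thresholds on $n$ are independent of $u$ and $v$. Therefore \eqref{key} holds for large $n$ with $\ou[B]$ and $\uu[B+h^n]$ in place of $u$ and $v$. Since $h^n_{t_0}\to\eps t_0$, this proves \eqref{claim}.
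\end{proof}

\subsection{Existence and stability}

\begin{theorem}\label{T:wellposed}
Assume one of {\rm(a)}, {\rm(b)}, {\rm(c)}. On an event of probability one, the following hold for every continuous $g$ (satisfying {\rm(c)} in that case).
\begin{enumerate}[(i)]
\item If $u$ is a subsolution and $v$ a supersolution for $B$, then $u\le v$ almost everywhere.
\item Problem \eqref{E:main} with $\zeta=B$ has exactly one solution $u^B$.
\item If $\zeta^n\to B$ uniformly and $\uu[\zeta^n]\le u^n\le\ou[\zeta^n]$ are measurable, then $u^n\to u^B$ almost everywhere and in $L^p(Q)$ for all $p<\infty$. This applies to any choice of classical viscosity solutions for smooth $\zeta^n$.
\item In case {\rm(a)}, for almost every $t$, the functions $\uu[B]$ and $\ou[B]$ are continuous and equal to $g$ at every point of $\del\Omega\times\{t\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{T:main} and Fubini's theorem, almost surely $\ou[B]=\uu[B]$ almost everywhere, for all $g$ in a countable dense set. Adding constants shows that $\ou$ and $\uu$ are $1$-Lipschitz functions of $g$ in the supremum norm. So the equality holds for all $g$.

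This proves (i), and (ii) follows from Proposition \ref{P:basic}(iv). Part (iii) follows from Proposition \ref{P:basic}(iii), Lemma \ref{L:sup} and dominated convergence.

For (iv), the law of the iterated logarithm shows that, at almost every $t$, both $B$ and $-B$ satisfy the hypothesis of Proposition \ref{P:attain}. Then $\ou\le g\le\uu$ on $\del\Omega\times\{t\}$. We conclude using $\uu\le\ou$ and semicontinuity.
\end{proof}

\section{Mean curvature flow with a prescribed boundary}\label{sec:mcf}

\subsection{Level sets and graphs}
For a noise intensity $\lambda>0$, consider
\begin{align}
du&=\tr\Big[\Big(\Id-\frac{Du\otimes Du}{|Du|^2}\Big)D^2u\Big]dt+\lambda|Du|\circ dB,\label{E:level}\\
du&=\tr\Big[\Big(\Id-\frac{Du\otimes Du}{1+|Du|^2}\Big)D^2u\Big]dt+\lambda\sqrt{1+|Du|^2}\circ dB .\label{E:graph}
\end{align}
In \eqref{E:level}, the level set $\{u=c\}$ moves by perturbed mean curvature, with prescribed boundary $\{g=c\}\cap\del\Omega$. In \eqref{E:graph}, the graph of $u$ moves by the same law.

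\begin{corollary}
In any bounded $C^1$ domain, the Dirichlet problems for \eqref{E:level} and \eqref{E:graph} satisfy all the conclusions of Theorem \ref{T:wellposed}. In particular, for all but countably many $c$, the regions $\{u^n>c\}$ given by any Wong--Zakai approximation converge in measure to $\{u^B>c\}$.
\end{corollary}

\begin{proof}
Both Hamiltonians are convex and satisfy our assumptions with $q=1$. Writing $\hat p=p/|p|$, the second-order terms correspond to $\Sigma=\Id-\hat p\otimes\hat p$ and $\Sigma=\Id-(1-\jp p^{-1})\hat p\otimes\hat p$. In both cases $\Sigma$ is bounded and $|D\Sigma|\le C/|p|$. So case (a) applies. The last assertion holds for every $c$ such that $\{u^B=c\}$ is a null set.
\end{proof}

\subsection{The noise is needed}\label{sec:example}
Let $\Omega=(0,1)$, $T=2$, $F=(t-1)_+|p|$ and $H=|p|$, so that both (a) and (b) hold. Let $g(x,t)=\gamma(t)$, where $\gamma$ is continuous with values in $[0,1]$, $\gamma(0)=0$, $\gamma(1/2)=1$, and $\gamma=0$ on $[3/4,2]$.

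For $\zeta^n_t=-t/n$, the function $u^n=0$ is a classical viscosity solution. Indeed, at the times when $g>0$ the equation is $u_t=-|u_x|/n$, and $0$ is a supersolution of it up to the boundary.

For $\zeta^n_t=t/n$, put $c_n(t)=(t-1)_++1/n$. A classical viscosity solution is
\[
u^n(x,t)=\max\Big\{\gamma(s):\ 0\le s\le t,\ \int_s^tc_n\ge\dist(x,\del\Omega)\Big\},
\]
with the value $0$ if the set is empty. It is a continuous nondecreasing function of $\int_0^tc_n-\dist(x,\del\Omega)$, so it solves the equation in $\Omega$. On the boundary it is at least $g$, and it is locally constant in $t$ wherever it exceeds $g$. It equals $1$ when $t>1$ and $\dist(x,\del\Omega)<(t-1)^2/2$.

Both sequences of paths tend to $0$. Hence $\ou[0]-\uu[0]\ge1$ on a nonempty open set, and the limit of the approximations depends on the approximating sequence.

\section{Possible extensions and open questions}\label{sec:open}

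\subsection{Several signals and general data}
Proposition \ref{P:key} allows several signals and nonconvex Hamiltonians. Conditions (a)--(c) serve only to produce a function $\chi$ satisfying (S) and (M). Outside these cases, a subsolution and a supersolution may lose the boundary values at the same point and time, in opposite directions. We do not know whether Theorem \ref{T:main} remains true in that generality.

\subsection{Coercivity}
Some hypothesis on the noise is necessary, as the example of Section \ref{sec:example} with $H=0$ shows. It would be interesting to know whether \eqref{A:coercive} can be dropped when $F$ is uniformly elliptic.

\subsection{Continuity}
For $q=1$, interior jumps already occur for the eikonal equation of Section \ref{sec:prelim}. For uniformly convex $H$ we expect the solution to be continuous in $\Omega\times[0,T)$. Our argument gives almost sure continuity only at each fixed point.

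\appendix
\section{Properties of pathwise viscosity solutions}

\begin{proof}[Proof of Proposition \ref{P:basic}]
(i) If $\zeta\in C^1$, then $K$ is $C^1$ in $(z,t)$, and $\del_tK=H(DK)\cdot(\dot\zeta-\dot\xi)$. Suppose that $U-\phi$ has a local maximum at $(y_0,t_0)$, and let $x_0$ be a maximizer in \eqref{U}. Then $DK_{t_0}(x_0-y_0)=D\phi(y_0,t_0)$, and
\[
(x,t)\mapsto u(x,t)-K_t(x_0-y_0)-\phi(x-x_0+y_0,t)
\]
has a local maximum at $(x_0,t_0)$, relative to $Q$. If \eqref{alt} fails, the classical inequality for this test function is exactly \eqref{ineq}.

For geometric equations, $\theta\circ u$ is again a classical subsolution, with datum $\theta\circ g$. This follows from a change of test function when $\theta$ is smooth with $\theta'>0$, and by approximation in general.

(ii) Lemma \ref{L:sup} bounds the $u^n$ from above, and Lemma \ref{L:initial} gives $u^\star(\cdot,0)\le g(\cdot,0)$. A pair admissible for $\zeta$ at $t_0$ is admissible for $\zeta^n$ near $t_0$ when $n$ is large, and the kernels converge locally uniformly. As $\Om$ is compact, the convolution $U$ of $u^\star$ is the upper half-relaxed limit of the convolutions $U^n$.

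Let $U-\phi$ have a strict local maximum at $(y_0,t_0)$. Along a subsequence, $U^n-\phi$ has local maxima at points $(y_n,t_n)\to(y_0,t_0)$, with $U^n(y_n,t_n)\to U(y_0,t_0)$. Let $x_n$ be the maximizers given by Definition \ref{D:sol}. A subsequence converges to a maximizer $x_0$ for $U(y_0,t_0)$, and $u^n(x_n,t_n)\to u^\star(x_0,t_0)$. Both \eqref{alt} and \eqref{ineq} pass to the limit. The additional requirement for geometric equations is preserved, because half-relaxed limits commute with $\theta$.

(iii) Let $(\zeta^n,x_n,t_n)\to(\zeta,x,t)$. Choose subsolutions $u^n$ for $\zeta^n$ that nearly attain $\ou[\zeta^n](x_n,t_n)$, and apply (ii). The argument for $\uu$ is symmetric.

(iv) Let $\zeta\in C^1$ first. For $\vartheta>0$, choose a smooth function $g_\vartheta$ within $\vartheta$ of $g(\cdot,0)$. If $C_\vartheta$ is large, the functions $g_\vartheta\pm(2\vartheta+C_\vartheta t)$ are a classical supersolution above $g$ and a classical subsolution below $g$. Their envelopes over $\vartheta$ take the initial datum continuously. Perron's method \cite{Is87}, \cite[Section 4]{CIL} then gives a function $w$ between them such that $w^*$ is a classical subsolution and $w_*$ is a classical supersolution. No comparison principle is needed for this.

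For general $\zeta$, take such functions $w^n$ for smooth paths $\zeta^n\to\zeta$. They are uniformly bounded by (i) and Lemma \ref{L:sup}. By (ii), their upper and lower half-relaxed limits are the required $u$ and $v$.
\end{proof}

\end{document}
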